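\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Js}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Cs}{$\mathrm{C}^*$-al\-ge\-bra}
\newcommand{\Css}{$\mathrm{C}^*$-sub\-al\-ge\-bra}
\newcommand{\spn}{\overline{\operatorname{span}}\,}
\newcommand{\tmin}{\underline{\tau}}
\newcommand{\dmax}{\overline{d}}
\newcommand{\cl}[1]{\langle #1\rangle}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}
\title{Solvable groups of unitaries and $\Js$-absorption of simple \Cs s}
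\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An infinite-dimensional simple \Cs{} generated by a countable solvable group of unitaries is shown to absorb the Jiang-Su algebra $\Js$ whenever it has only finitely many extremal tracial states. A relative form of this theorem gives $\Js$-absorption for crossed products whose coefficient algebras need not be simple, $\Js$-absorbing, or of finite nuclear dimension.
\end{abstract}

\section{Introduction}

In 2016, Y.~Sato \cite{Sat} proved that absorption of the Jiang-Su algebra $\Js$ passes from a unital separable simple nuclear \Cs{} to its crossed products by amenable groups, under a condition on traces. That condition has recently been removed \cite{OAI}. In these theorems the crossed product inherits its regularity from the coefficient algebra. It can also happen that the group creates regularity which the coefficients do not have. G.~A.~Elliott and Z.~Niu \cite{EN} showed that $C(X)\rtimes\Z$ is $\Js$-absorbing for every uniquely ergodic minimal homeomorphism of an infinite compact metric space, whatever the dimension of $X$. Both the group and the scarcity of traces matter here: there are minimal homeomorphisms whose crossed products do not absorb $\Js$ \cite{GK}, and there are simple nuclear infinite-dimensional \Cs s with a unique trace which do not absorb $\Js$ \cite{Vil}. This raises the question whether an infinite-dimensional simple \Cs{} with few traces must absorb $\Js$ as soon as it is generated by an amenable group. We answer this question for all solvable groups.

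Let $\cS$ be the class of countable groups $G$ having a finite series of normal subgroups
\[G=G_0\supset G_1\supset\dots\supset G_\ell=\{1\},\qquad \ell\geq1,\]
in which every $G_i/G_{i+1}$ is abelian or locally finite. These groups are amenable. The class contains the countable virtually solvable groups, and it is closed under subgroups, quotients and restricted wreath products. Our main theorem reads as follows.

\begin{theorem}\label{ThmMain}
Let $A$ be a unital simple \Cs{} generated by a group $G\in\cS$ of unitaries. Suppose that $G$ has a normal subgroup $N$ such that the \Css{} $B$ generated by $N$ has no non-zero finite-dimensional representation, and the set of $G$-invariant tracial states of $B$ has only finitely many extreme points. Then $A\otimes\Js\cong A$.
\end{theorem}

Taking $N=G$ and using \cite{Ror}, \cite{CETWW}, we obtain a structure theorem for representations of these groups.

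\begin{corollary}\label{CorMain}
Let $G$ be a countable virtually solvable group, or any group in $\cS$. Every simple quotient of $\mathrm{C}^*(G)$ with finitely many extremal tracial states is a matrix algebra or is $\Js$-absorbing. In particular it has strict comparison, stable rank one, and nuclear dimension at most one.
\end{corollary}

The examples of \cite{GK} are generated by countable metabelian groups, so the assumption on traces cannot be dropped. We do not settle the question for all amenable groups, and we make no claim about the UCT for general quotients of $\mathrm{C}^*(G)$.

For finitely generated nilpotent groups, Corollary \ref{CorMain} goes back to C.~Eckhardt and P.~McKenney \cite{EM}, and for virtually polycyclic groups to Eckhardt and J.~Wu \cite{EW}. No assumption on traces is needed there, because $\mathrm{C}^*(G)$ itself has finite nuclear dimension. This is no longer true for $\Z\wr\Z$. For free actions on compact spaces, $\Js$-absorption has been obtained through Rohlin towers and dynamical comparison, see \cite{KS}, \cite{KN}, \cite{Nar}, \cite{GL}. Twisted group algebras of amenable groups are studied by T.~Omland \cite{Oml}, whose result for abelian groups we use below. In Theorem \ref{ThmMain} the rank of the group, the kernel of the representation, and the stabilizers of the actions which occur are all unrestricted.

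As in \cite{Sat}, von Neumann algebra theory provides invariant matrix algebras up to an error of small trace, and the difficulty is to show that this error is small in the sense of Cuntz. Strict comparison of the coefficients is not available for this purpose. Instead we climb a normal series of $N$ in the manner of G.~W.~Mackey \cite{Mac}. At each step we prove a weak comparison theorem for one more invariant subalgebra, and then replace that subalgebra by its weak closure. After finitely many steps a type II algebra appears, and the resulting matrix algebras are carried back to $A$.

\bigskip

\noindent We use the following notation. A group of unitaries acts on any algebra containing it by $g(x)=gxg^*$. We write $x\precsim y$ for Cuntz subequivalence, $x^{\oplus r}$ for the direct sum of $r$ copies of $x$, and $d_\tau(x)=\lim_n\tau(x^{1/n})$. Recall that $x+y\precsim x\oplus y$, that $(a^*a-\varepsilon)_+$ and $(aa^*-\varepsilon)_+$ are equivalent, and that
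\begin{equation}\label{EqBasic}
x\leq y+\varepsilon\quad\Longrightarrow\quad (x-\varepsilon)_+\precsim y
\end{equation}
for positive $x$ and $y$. We fix a free ultrafilter $\omega$ on $\N$. The superscript $\omega$ denotes the norm ultrapower of a \Cs{} and the tracial ultrapower of a finite von Neumann algebra. Order zero maps are completely positive and contractive.

\section{Comparison with amplified targets}

This section deals with the three kinds of algebras which will appear later as fibres.

\begin{proposition}\label{PropFibre}
Let a countable amenable group $H$ act on a unital separable \Cs{} $K$. Let $e_i,f_i,c_i$, $i=1,\dots,m$, be positive elements of $K$ such that $f_i$, $c_i$ are contractions, $f_ie_i=e_i$, and
\[\sum_i\nu(f_i)<\sum_i\nu(c_i)\]
for every $H$-invariant tracial state $\nu$. Then $\bigoplus_ie_i\precsim(\bigoplus_ic_i)^{\oplus r}$ in $K\rtimes H$ in each of the following cases.
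\begin{enumerate}
\item $K$ is commutative, $H\in\cS$ has a series of length $\ell$, and $r=4^\ell$. Moreover, either $\sum_i\nu(c_i)\geq1$ for all such $\nu$, or the action is minimal with finitely many ergodic measures.
\item $K$ is an AF-algebra and $r=3$.
\item $K$ is simple, has a unique tracial state and strict comparison, and $r=1$.
\end{enumerate}
\end{proposition}

Case (iii) is immediate. For (i), write $K=C(Y)$ and let $\cM(H)$ be the set of invariant probability measures. Until the end of the proof of (i), a \emph{function} is a bounded map $Y\to\{0,1,2,\dots\}$. We abbreviate lower and upper semicontinuous to lsc and usc. For an open set $O$, let $\cl{O}$ be the class, in the Cuntz semigroup of $C(Y)\rtimes H$, of a positive element of $C(Y)$ with open support $O$. For an lsc function $u$ put
\[\cl u=\sum_{k\geq1}\cl{\{u\geq k\}}.\]
This assignment is monotone and $H$-invariant. It is also additive. Indeed, if $a,b\geq0$ have open supports $O,O'$, and $x\in M_2(C(Y))$ has rows $(a,b)$ and $ab(-b,a)$, then $xx^*$ is diagonal, while $x^*x$ has the same range as $a\oplus b$ at every point. Hence $\cl O+\cl{O'}=\cl{O\cup O'}+\cl{O\cap O'}$. Repeated use of this identity rearranges any finite family of open sets into a decreasing one.

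The next lemma passes from a group to a normal subgroup. The use of greedy matching together with a doubling estimate is taken from \cite{Nar}; compare also the treatment of extensions in \cite{KN}.

\begin{lemma}\label{LemStep}
Let $H'$ be a normal subgroup of $H$ with $H/H'$ abelian or locally finite. Let $w$ be a usc function and $v$ an lsc function with $\nu(w)<\nu(v)$ for all $\nu\in\cM(H)$. For every $\eta>0$ there are lsc functions $t,u$ such that
\[w\leq t+u,\qquad\cl t\leq2\cl v,\qquad\nu(u)<\eta\quad\text{for all }\nu\in\cM(H').\]
\end{lemma}

\begin{proof}
Given a sequence $g_1,g_2,\dots$ in $H$, we \emph{sweep} $w$ into $v$ by setting $w_0=w$, $v_0=v$ and
\[m_n=\min\{w_{n-1},\,v_{n-1}\circ g_n\},\qquad w_n=w_{n-1}-m_n,\qquad v_n=v_{n-1}-m_n\circ g_n^{-1}.\]
Since $w_n=(w_{n-1}-v_{n-1}\circ g_n)_+$ and $v_n=(v_{n-1}-w_{n-1}\circ g_n^{-1})_+$, each $w_n$ is usc and each $v_n$ is lsc. Their decreasing limits satisfy
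\begin{equation}\label{EqSweep}
w=w_\infty+\sum_nm_n,\qquad v=v_\infty+\sum_nm_n\circ g_n^{-1},\qquad w_\infty\cdot(v_\infty\circ g_n)=0\ \text{ for all }n.
\end{equation}

We claim that for every lsc $u\geq w_n$ and every usc $s\leq v_n$ there are lsc functions $t_1,\dots,t_n$ with
\[w\leq u+\sum_it_i,\qquad s+\sum_it_i\circ g_i^{-1}\leq v.\]
This is trivial for $n=0$. For $n\geq1$, the usc function $(w_{n-1}-u)_+$ is at most $m_n$, hence at most the lsc function $(v_{n-1}-s)\circ g_n$. Applying normality of $Y$ to the level sets, we find an lsc $t_n$ and a usc $\bar t_n$ with
\[(w_{n-1}-u)_+\leq t_n\leq\bar t_n\leq(v_{n-1}-s)\circ g_n.\]
The claim for $n-1$, applied to $u+t_n$ and $s+\bar t_n\circ g_n^{-1}$, completes the induction. In particular,
\begin{equation}\label{EqOpen}
\text{for every lsc $u\geq w_n$ there is an lsc $t$ with $w\leq u+t$ and $\cl t\leq\cl v$.}
\end{equation}

The set of probability measures with $\nu(v-w)\leq0$ is compact. We may therefore replace $H$ by a subgroup containing $H'$ and assume that $H/H'$ is finitely generated abelian or finite. Then $H/H'$ has a F\o lner sequence $(Q_k)$ with $Q_k^{-1}Q_k=Q_{2k}$ and $|Q_{2k}|\leq\kappa|Q_k|$ for a constant $\kappa$. Choose $\beta>0$ with $\nu(v)>\beta$ on $\cM(H)$.

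First sweep along a sequence which runs through all of $H$. For an ergodic $\nu\in\cM(H)$, (\ref{EqSweep}) gives $\nu(v_\infty)\geq\nu(v)-\nu(w)>0$. So almost every orbit meets $\{v_\infty>0\}$, and $w_\infty=0$ almost everywhere. By ergodic decomposition, $\nu(w_n)\to0$ for all $\nu\in\cM(H)$. The convergence is uniform by Dini's theorem for usc functions. Hence for some $n$ the function $w'=w_n$ satisfies $\nu(w')<\beta/\kappa$ on $\cM(H)$. The group $H/H'$ acts on $\cM(H')$, and limits of F\o lner averages lie in $\cM(H)$. By semicontinuity we can thus fix $k$ such that
\begin{equation}\label{EqDoubling}
\sum_{q\in Q_{2k}}(q\nu)(w')<\beta|Q_k|<\sum_{q\in Q_k}(q\nu)(v)\qquad\text{for all }\nu\in\cM(H').
\end{equation}

Now sweep $w'$ into a fresh copy of $v$, along a sequence $(g_n)$ which runs through the preimage of $Q_k$ in $H$. Denote the resulting functions by $w'_n,v'_n,m'_n$. Suppose that $\nu(w'_\infty)>0$ for an ergodic $\nu\in\cM(H')$. By (\ref{EqSweep}), $v'_\infty$ vanishes $q\nu$-almost everywhere for each $q\in Q_k$. Therefore
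\[\sum_{q\in Q_k}(q\nu)(v)=\sum_n\sum_{q\in Q_k}(g_n^{-1}q\nu)(m'_n)\leq\sum_{q\in Q_{2k}}(q\nu)(w'),\]
contrary to (\ref{EqDoubling}). As before, it follows that $\nu(w'_n)<\eta$ on $\cM(H')$ for some $n$. Replacing the level sets of $w'_n$ by small open neighborhoods and using Dini's theorem for their closures, we get an lsc $u\geq w'_n$ with $\nu(u)<\eta$ on $\cM(H')$. It remains to apply (\ref{EqOpen}) to the second sweep and then to the first.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropFibre} {\rm(i)}]
Put $w=\sum_i1_{\{f_i=1\}}$ and $v=\sum_i1_{\{c_i>0\}}$. Then $\nu(w)<\nu(v)$ on $\cM(H)$, and it suffices to find an lsc $t\geq w$ with $\cl t\leq4^\ell\cl v$. Let $H=H_0\supset\dots\supset H_\ell=\{1\}$ be the series, and let $j\geq1$ be the least index for which the $H_j$-orbits have bounded cardinality.

We first choose a usc function $W\geq w$ with $\nu(W)<\nu(2v)$ on $\cM(H)$ such that, if $j>1$, then $\nu(W)\geq\gamma$ on $\cM(H_{j-1})$ for some $\gamma>0$. If $j=1$, take $W=w$. If $\sum_i\nu(c_i)\geq1$ on $\cM(H)$, take $W=w+1$. In the remaining case the action is minimal. The points whose $H_{j-1}$-orbit has at most $n$ elements form a closed $H$-invariant set, so all $H_{j-1}$-orbits are infinite. By the marker lemma \cite[Lemma 6.7]{KM}, there are Borel sets which meet every $H_{j-1}$-orbit and are arbitrarily small for each of the finitely many ergodic measures of $H$. By outer regularity and compactness there is an equally small closed set $E$ such that finitely many $H_{j-1}$-translates of $E$ cover $Y$. Take $W=w+1_E$.

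Put $v^{(0)}=2v$. Suppose that $i+1<j$ and $\nu(W)<\nu(v^{(i)})$ on $\cM(H_i)$. Lemma \ref{LemStep} with $\eta=\gamma/2$ gives an lsc $t$ with $\cl t\leq2\cl{v^{(i)}}$ and $\nu(t)>\nu(W)/2$ on $\cM(H_{i+1})$. Put $v^{(i+1)}=2t$ and continue. Finally apply the lemma to $W$, $v^{(j-1)}$ and $H_j\subset H_{j-1}$, with $\eta^{-1}$ larger than the cardinality of every $H_j$-orbit. The uniform measures on these orbits show that $u=0$. Hence $W\leq t$ and $\cl t\leq2\cl{v^{(j-1)}}\leq4^j\cl v$.
\end{proof}

For (ii) we use the comparison theorem of E.~Glasner and C.~Liu.

\begin{theorem}[{\cite[Theorem A (i)]{GL}}]\label{ThmGL}
Let a countably infinite amenable group $H$ act on a compact zero-dimensional space $Y$. Let $a,b\in C(Y,\Z)$ be non-negative with $\nu(a)<\nu(b)$ for all $\nu\in\cM(H)$. Then there are finitely many non-negative $a_h\in C(Y,\Z)$ with $a=\sum_ha_h$ and $\sum_hha_h\leq b$.
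\end{theorem}

\begin{proof}[Proof of Proposition \ref{PropFibre} {\rm(ii)}]
Hereditary subalgebras of AF-algebras have approximate units of projections. It therefore suffices to consider $p,q\in K_0(K)_+$ with $\nu(p)<\nu(q)$ for all invariant traces $\nu$, and to bring $p$ below $3q$ by repeatedly splitting it into positive summands and translating them. We may assume that $H$ is infinite, by passing to $H\times\Z$. For a sufficiently large F\o lner set $F$, every tracial state of $K$ is greater than $1$ on $\sum_{h\in F}h(q-p)$. Hence
\begin{equation}\label{EqAF}
[1]+\sum_{h\in F}hp\leq\sum_{h\in F}hq.
\end{equation}
Put $n=|F|$ and $M=2n^3$.

Write $K$ as the closure of an increasing union of unital finite-dimensional subalgebras $K^{(k)}$, whose simple summands we call blocks. We shall use the following fact.
\begin{itemize}
\item[$(*)$] If $x\in K_0(K)$ is non-positive in all representations of dimension at most $d$, then for large $k$ it is non-positive in all blocks of $K^{(k)}$ of size at most $d$.
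\end{itemize}
Otherwise K\"onig's lemma would give an infinite path of such blocks on which $x$ is positive. The sizes along this path are eventually constant, so the path defines a representation contradicting the hypothesis.

Starting with $p_0=p$, $q_0=q$, we construct $0\leq p_d\leq p$ and $0\leq q_d\leq q$ such that $p_d$ vanishes in all representations of dimension at most $d$, and $q-q_d$ is obtained from $p-p_d$ by splitting and translating. Suppose $p_d,q_d$ are given. Then $\nu(p_d)<\nu(q_d)$ for all invariant traces. Let $Y$ be the compact set of normalized characters of unital representations of $K$ on $\C^{d+1}$. If $Y$ is empty, nothing needs to be changed. The integer-valued functions $\hat x(t)=(d+1)t(x)$, $x\in K_0(K)$, separate the points of $Y$. So Theorem \ref{ThmGL} gives $\hat p_d=\sum_ha_h$ with $\sum_hha_h\leq\hat q_d$.

Choose $k$ so large that each $a_h(t)$ depends only on $t|_{K^{(k)}}$, and that $p_d$ is represented by a projection over $K^{(k)}$ living on blocks of size greater than $d$. A point $t\in Y$ with $t(p_d)>0$ then corresponds to a single block of size $d+1$. Thus there are $x_h\geq0$ with $\sum_hx_h\leq p_d$ and $\hat x_h=a_h$. By $(*)$, at a sufficiently late stage we have $\sum_hhx_h\leq q_d$ in all blocks of size at most $d+1$. Let $y_h$ be the part of $hx_h$ in these blocks. Then $\hat y_h=ha_h$, and
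\[p_{d+1}=p_d-\sum_hh^{-1}y_h,\qquad q_{d+1}=q_d-\sum_hy_h\]
are as required. In this way one copy of $q$ takes care of $p-p_M$.

By $(*)$, at late stages $p_M$ lives on blocks of size greater than $M$, and so does any finite sum of translates of its summands. Division with remainder in each block gives $p_M=nx+y$ with $x,y\geq0$ and $My\leq n[1]$. Translate $nx$ to $P=\sum_{h\in F}hx$. By (\ref{EqAF}) we have $nP\leq\sum_{h\in F}hq$. Dividing the ranks of the $hq$ by $n$ in each block of a later stage, we obtain
\[P=\sum_{h\in F}P_h+y',\qquad 0\leq nP_h\leq hq,\qquad 0\leq My'\leq n[1].\]
Since $n\,h^{-1}P_h\leq q$ for each of the $n$ elements $h\in F$, unperforation gives $\sum_hh^{-1}P_h\leq q$. Finally, $z=y+y'$ satisfies $n^2z\leq[1]\leq\sum_{h\in F}hq$. In each block of a late stage we therefore have $nz\leq hq$ for some $h\in F$. So $z=\sum_{h\in F}z_h$ with $0\leq nz_h\leq hq$, and again $\sum_hh^{-1}z_h\leq q$.
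\end{proof}

\section{Tracial completion of invariant subalgebras}

From now on $A,G,N,B$ are as in Theorem \ref{ThmMain}. Note that $A$ is separable, nuclear and infinite-dimensional. By F\o lner averaging, an invariant state of an invariant subalgebra always extends to an invariant state. Invariant states of $A$ or of $B$ are tracial. We extend the extremal invariant states of $B$ to tracial states $\tau_1,\dots,\tau_{n_0}$ of $A$, and for a non-empty set $I$ of indices we put
\[M_I=\bigoplus_{i\in I}\pi_{\tau_i}(A)''.\]
By extremality, every $G$-invariant projection in the weak closure of $B$ in $M_I$ is a sum of units of these summands.

\begin{definition}\label{DefStage}
A \emph{stage} $(\cA,R)$ consists of a unital \Cs{} $\cA$ containing $A$ unitally, a $G$-invariant unital \Css{} $R$, and a $*$-homomorphism $\pi:\cA\to M_I$, for some $I$, which extends the canonical map on $A$. Writing $\tau_i$ also for $\tau_i\circ\pi$, we require the following.
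\begin{enumerate}
\item $\cA=\spn RG$, and $\cA=A$ if $R$ is finite-dimensional.
\item $\pi$ maps $R$ isomorphically onto a type I von Neumann subalgebra of $\pi(N)''$, and $G$ acts ergodically on the centre $D$ of $R$.
\item Every $G$-invariant state of $\cA$ which agrees with the $\tau_i$ on $R$ agrees on $\spn RN$ with a convex combination of the $\tau_i$, $i\in I$.
\end{enumerate}
\end{definition}

By (ii), the traces $\tau_i$, $i\in I$, have the same restriction to $R$, which we call $\tau$. Also $R\cong M_n\otimes D$ for some $n$, and $D$ is diffuse or finite-dimensional. The pair $(A,\C)$, with $I$ the set of all indices, is a stage. We put
\[\tmin(x)=\min_{i\in I}\tau_i(x),\qquad\dmax(x)=\max_{i\in I}d_{\tau_i}(x).\]

\begin{definition}\label{DefComp}
Let $(\cA,R)$ be a stage and $R\subset C\subset\cA$ a \Css. We say that $C$ has \emph{relative comparison} if there is $r\in\N$ with the following property. For every $c\in C_+$ with $\tmin(c)>0$ there is $\delta>0$ such that, whenever $e\in C_+$, $\dmax(e)<\delta$ and $\varepsilon>0$, there is a projection $z\in D$ with
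\[\tau(z)>1-\varepsilon,\qquad(zez-\varepsilon)_+\precsim c^{\oplus r}\ \text{ in }\cA.\]
\end{definition}

\begin{definition}\label{DefZ}
Let $\cA$ be a \Cs{} containing $A$ unitally, equipped with tracial states $\tau_i$, $i\in I$. A \Css{} $C$ has \emph{property {\rm(Z)}} in $\cA$ if the following hold.
\begin{itemize}
\item[(Z1)] For every non-zero $a\in A_+$ there is $c\in C_+$ with $\tmin(c)>0$ and $c\precsim a$ in $\cA$.
\item[(Z2)] There is $m\in\N$ such that, for every $k\in\N$, finite $F\subset G$ and $\varepsilon>0$, there are an order zero map $\varphi:M_k\to\cA$ and $e\in C_+$ with $\dmax(e)<\varepsilon$ and
\[\|[\varphi(x),g]\|\leq\varepsilon\|x\|\quad(x\in M_k,\ g\in F),\qquad(1-\varphi(1)-\varepsilon)_+\precsim e^{\oplus m}.\]
\end{itemize}
A stage $(\cA,R)$ is \emph{regular} if either $R$ is infinite-dimensional and has property (Z) in $\cA$, or $R$ is finite-dimensional and $A\otimes\Js\cong A$.
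\end{definition}

Our aim is to show that $(A,\C)$ is regular. The following proposition allows us to enlarge $R$.

\begin{proposition}\label{PropCompletion}
Let $(\cA,R)$ be a stage and $C$ a $G$-invariant \Cs{} with $R\subset C\subset\spn RN$. There is a finite, possibly empty, family of stages $(\cA^+,R^+)$, called the successors along $C$, with the following properties.
\begin{enumerate}
\item Each comes with a $*$-homomorphism $\theta:\cA\to\cA^+$ fixing $A$, such that $\theta(C)$ is a weakly dense subalgebra of $R^+$, $\theta(C'\cap\cA)$ commutes with $R^+$, and $\theta|_R$ preserves $\tau$.
\item If $C$ has relative comparison and all successors along $C$ are regular, then $(\cA,R)$ is regular.
\end{enumerate}
\end{proposition}

Let $J=\{x\in C^\omega\mid\lim_{n\to\omega}\tau_i(x_n^*x_n)=0\text{ for all }i\in I\}$. In $\cA^\omega$ we consider
\[P=\spn C^\omega G,\qquad P_0=\spn JG.\]
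Then $P$ is a \Cs{} containing $\cA$, and $P_0$ is an ideal of $P$. It is essential that \emph{an approximate unit of $J$ is an approximate unit of $P_0$}. Put $Q=P/P_0$. The map $\pi$ induces a $*$-homomorphism $Q\to M_I^\omega$, and hence traces $\tau_i$ on $Q$. By Kaplansky's density theorem, it identifies the image $\widetilde C$ of $C^\omega$ in $Q$ with $(\pi(C)'')^\omega$.

\begin{lemma}\label{LemLift}
If $\widetilde C$ has property {\rm(Z)} in $Q$, then $C$ has property {\rm(Z)} in $\cA$.
\end{lemma}

\begin{proof}
Let $a\in A_+$ be non-zero, and take $c\in(C^\omega)_+$ whose image in $Q$ is as in (Z1). Choose $\gamma>0$ with $\tmin((c-\gamma)_+)>0$. There is $v\in P$ such that $v^*av-c$ has norm less than $\gamma$ modulo $P_0$. So there is a positive contraction $h\in J$ with $\|(1-h)(v^*av-c)(1-h)\|<\gamma$. For $\omega$-almost all $n$, the element $((1-h_n)c_n(1-h_n)-\gamma)_+$ of $C$ is Cuntz subequivalent to $a$ and has positive value under each $\tau_i$. This proves (Z1).

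Let $\varphi':M_k\to Q$ and $e'\in\widetilde C$ be as in (Z2). Replacing $e'$ by its support, we may assume that it is a projection. We lift $\varphi'$ by the method of \cite[Section 3]{Sat}. Since the cone over $M_k$ is projective \cite{Lor}, $\varphi'$ has an order zero lift $\psi:M_k\to P$. Let $(h_\lambda)$ be a quasicentral approximate unit of $P_0$. The lifts $(1-h_\lambda)^{1/2}\psi(\cdot)(1-h_\lambda)^{1/2}$ are asymptotically order zero, and the norms of their commutators with $F$ converge to those of $\varphi'$. By projectivity again, they are asymptotically close to order zero maps. We thus get an order zero map $\varphi:M_k\to P$ such that $\|[\varphi(x),g]\|\leq2\varepsilon\|x\|$ for $g\in F$, and the image of $\varphi(1)$ is at distance less than $\varepsilon$ from $\varphi'(1)$.

Lift $e'$ to a positive contraction $b\in C^\omega$. There are $v_1,\dots,v_m\in P$ and a positive $y\in P_0$ with
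\[1-\varphi(1)\leq\sum_jv_j^*(b-1/2)_+v_j+y+3\varepsilon.\]
Choose a positive contraction $h\in J$ with $\|y-hyh\|<\varepsilon$. Then $y\leq\|y\|(h-\gamma)_++2\varepsilon$ for a small $\gamma>0$. Represent $\varphi$ by order zero maps $\varphi_n:M_k\to\cA$, and put $e_n=(b_n-1/2)_++(h_n-\gamma)_+\in C$. For $\omega$-almost all $n$ we have $\|[\varphi_n(x),g]\|\leq3\varepsilon\|x\|$ for $g\in F$, and
\[(1-\varphi_n(1)-6\varepsilon)_+\precsim e_n^{\oplus(m+1)},\qquad d_{\tau_i}(e_n)\leq2\tau_i(b_n)+\gamma^{-1}\tau_i(h_n)<3\varepsilon.\]
This proves (Z2) with $m+1$ in place of $m$.
\end{proof}

\begin{lemma}\label{LemDescend}
If $C$ has relative comparison and property {\rm(Z)} in $\cA$, then $(\cA,R)$ is regular.
\end{lemma}

\begin{proof}
Let $r$ and $m$ be the constants in Definitions \ref{DefComp} and \ref{DefZ}, and let $a\in A_+$ be non-zero. As $A$ is simple, unital and infinite-dimensional, there is a non-zero $b\in A_+$ with $b^{\oplus mr}\precsim a$. So (Z1) gives $c\in C_+$ with $\tmin(c)>0$ and $c^{\oplus mr}\precsim a$. Let $\delta$ correspond to $c$.

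Suppose that $R$ is finite-dimensional, so that $\cA=A$. For small $\varepsilon$ the projection $z$ of Definition \ref{DefComp} must be $1$. Hence $e\precsim c^{\oplus r}$ whenever $e\in C_+$ and $\dmax(e)<\delta$. For $\varepsilon<\min\{\delta,1\}$, the map $\varphi$ of (Z2) therefore satisfies $(1-\varphi(1)-\varepsilon)_+\precsim a$. Apply the order zero functional calculus with $f(t)=\min\{1,t/(1-\varepsilon)\}$. Then $\|f(\varphi)-\varphi\|\leq\varepsilon$ and $1-f(\varphi)(1)\precsim a$. We have thus found, for each $k$ and each non-zero $a\in A_+$, arbitrarily central order zero maps $\psi:M_k\to A$ with $1-\psi(1)\precsim a$. For a unital separable simple nuclear \Cs{} this implies $\Js$-absorption by \cite[Theorem 4.1]{HO}, which rests on the method of \cite{MS}.

Suppose that $R$ is infinite-dimensional, so that $D$ is diffuse. Take a projection $p\in D$ with $0<\tau(p)<\delta$. Relative comparison with $\varepsilon<\tau(p)$ gives a non-zero projection $zp\precsim a$. This is (Z1) for $R$.

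Next let $\varepsilon>0$, take a projection $p\in D$ with $0<\tau(p)<\varepsilon$, and let $\delta'$ correspond to $p$. Take $\varphi$ and $e$ as in (Z2) for the tolerance $\min\{\varepsilon,\delta'\}$. For some $\gamma\in(0,\varepsilon)$ we have $(1-\varphi(1)-2\varepsilon)_+\precsim(e-\gamma)_+^{\oplus m}$. Relative comparison and the identity $e=e^{1/2}ze^{1/2}+e^{1/2}(1-z)e^{1/2}$ give
\[(e-\gamma)_+\precsim(zez-\gamma)_+\oplus(1-z)\precsim(p+1-z)^{\oplus(r+1)}\]
for a projection $z\in D$ with $\tau(1-z)<\varepsilon$. Since $\dmax(p+1-z)<2\varepsilon$, this is (Z2) for $R$ with the constant $m(r+1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropCompletion}]
If $C$ is finite-dimensional, then $\cA=A$. By simplicity of $A$, the pair $(A,C)$ is a stage. We take it as the only successor, and there is nothing to prove.

Suppose that $C$ is infinite-dimensional. Let $W\subset\widetilde C$ be the copy of $\pi(C)''$ consisting of constant sequences, and let $p$ be a minimal $G$-invariant central projection of $W$. Then $p$ is central in $Q$, and corresponds to the unit of $M_{I'}$ for some $I'\subset I$. The algebra $pW$ is infinite-dimensional. Indeed, it contains a copy of $R$ by ergodicity, and it contains a copy of $C$ if $\cA=A$. By ergodicity it is of type I or of type II$_1$.

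If $pW$ is of type I, we define a successor by $R^+=pW$ and $\cA^+=\spn R^+G\subset pQ$, with index set $I'$ and the natural map $\theta$. Assertion (i) and the first two conditions of Definition \ref{DefStage} are clear. Let $\rho$ be an invariant state of $\cA^+$ which agrees with the trace on $R^+$. Then $\rho\circ\theta$ agrees with $\tau$ on $R$, and so it equals a convex combination $\sum_{i\in I}\lambda_i\tau_i$ on $\spn RN$, which contains $CN$. For $x\in W$ and $u\in N$ we have $|\rho(pxu)|\leq\rho(pxx^*)^{1/2}$. By density of $C$ in $W$ for the trace norm, it follows that $\rho(pxu)=\sum_i\lambda_i\tau_i(xu)$ for all such $x$ and $u$. Taking $x=p$ and $u=1$, we see that $\lambda_i=0$ outside $I'$. Thus $(\cA^+,R^+)$ is a stage. If it is regular, then $p\widetilde C$ has property (Z) in $pQ$.

If $pW$ is of type II$_1$, we define no successor. Being a subalgebra of the finite injective algebra $M_{I'}$, it is injective with separable predual. Hence it absorbs the hyperfinite II$_1$ factor \cite{Con}. By \cite[Theorem A]{SW}, every action of a countable amenable group on such an algebra is cocycle conjugate to its tensor product with the trivial action on that factor. Consequently, for every $k$ there is a unital embedding $\psi$ of $M_k$ into the fixed point algebra of $(pW)^\omega=p\widetilde C$. Its image commutes with $A$ in $pQ$, so (Z2) holds with $e=0$. For non-zero $a\in A_+$, write $1=\sum_{j=1}^kx_j^*ax_j$ in $A$ and put $v=\sum_jx_j\psi(e_{j,1})$. Then $v^*av=\psi(e_{1,1})$, which gives (Z1). So $p\widetilde C$ has property (Z) in $pQ$ in this case as well.

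If all successors are regular, we conclude by summing over the finitely many $p$ that $\widetilde C$ has property (Z) in $Q$. Now (ii) follows from Lemmas \ref{LemLift} and \ref{LemDescend}.
\end{proof}

\section{Comparison over a type I subalgebra}

In this section we fix a stage $(\cA,R)$. Let $S$ be the spectrum of $D$, and $\mu$ the measure on $S$ given by $\tau$. Projections in $D$ are identified with clopen subsets of $S$. If $D$ is central in a \Cs{} $K$, we write $K_s$ for the fibre at $s\in S$, and $x(s)$ for the image of $x\in K$ in $K_s$. We prove relative comparison in two opposite situations.

\begin{proposition}\label{PropField}
Let $K\subset R'\cap\spn RN$ be a $G$-invariant \Cs{} generated by $D$ and countably many further elements. Suppose that one of the following holds.
\begin{enumerate}
\item $K$ is commutative.
\item Every $K_s$ is an AF-algebra.
\item Almost every $K_s$ is simple, with a unique tracial state and strict comparison.
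\end{enumerate}
Then $\mathrm{C}^*(R,K)$ has relative comparison. In particular, $R$ itself has relative comparison.
\end{proposition}

For $u\in G$, let $p_u$ be the largest projection of $D$ such that $u$ acts trivially on $Dp_u$.

\begin{proposition}\label{PropOrbit}
Let $L\subset N$ be a normal subgroup of $G$ such that $up_u\in R$ for all $u\in L$. Then $\spn RL$ has relative comparison.
\end{proposition}

Both proofs use measurable towers.

\begin{lemma}\label{LemTower}
Let $\Gamma$ be a subgroup of $G$, $F\subset\Gamma$ a finite set, and $\eta>0$. There are finitely many non-zero projections $z_j\in D$ and finite sets $T_j\subset\Gamma$ such that the levels $t(z_j)$, $t\in T_j$, are mutually orthogonal, and the interior levels have total trace greater than $1-\eta$. Here $t(z_j)$ is called interior if for every $g\in F$ there is $t'\in T_j$ such that $t'^{-1}gt$ acts trivially on $Dz_j$. If $\Gamma=G$ and $D$ is diffuse, all $|T_j|$ can be taken larger than a given number.
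\end{lemma}

\begin{proof}
Realize the action on a standard probability space. By \cite{CFW}, its orbit relation is an increasing union of finite Borel equivalence relations, up to a null set. Choose one of these such that $Fx$ lies in the class of $x$ for all $x$ outside a set of measure less than $\eta/3$. Partition a transversal into countably many Borel sets such that, on each of them, the classes are enumerated without repetition by a fixed finite set $T$, and the truth of each equation $gtx=t'x$ ($g\in F$, $t,t'\in T$) does not depend on $x$. Keep sufficiently many of these pieces. If $\Gamma=G$ and $D$ is diffuse, almost every orbit is infinite. The class sizes then tend to infinity almost everywhere, so the small classes can be discarded.
\end{proof}

\begin{lemma}\label{LemErgodic}
Let $K$ be as in Proposition \ref{PropField}, $x\in K$ self-adjoint, and $(F_n)$ a left F\o lner sequence of $G$. Put
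\[x_n=\frac1{|F_n|}\sum_{g\in F_n}g^{-1}(x),\qquad m_n(s)=\min\operatorname{Sp}(x_n(s)).\]
Then $m_n$ converges to the constant $\tmin(x)$ in $L^1(S,\mu)$.
\end{lemma}

\begin{proof}
The functional $y\mapsto\int\min\operatorname{Sp}(y(s))\,d\mu(s)$ is superlinear on the self-adjoint part of $K$. By the Hahn-Banach theorem it is dominated by a linear functional $\rho_n$ with $\rho_n(x_n)=\int m_n\,d\mu$. Then $\rho_n$ is a state extending $\tau|_D$. Any limit point $\rho$ of $|F_n|^{-1}\sum_{g\in F_n}\rho_n\circ g^{-1}$ is an invariant state of $K$ extending $\tau|_D$. Extend $\operatorname{tr}\otimes\rho$ from the matrix algebra $\mathrm{C}^*(R,K)$ over $K$ to $\cA$, and average over $G$. This gives an invariant state which agrees with $\tau$ on $R$ and with $\rho$ on $K$. By Definition \ref{DefStage} (iii), $\rho(x)\geq\tmin(x)$. Therefore $\liminf_n\int m_n\,d\mu\geq\tmin(x)$.

Choose $i$ with $\tau_i(x)=\tmin(x)$, and define $E:K\to D$ by $\tau(E(y)d)=\tau_i(yd)$ for $d\in D$. This is an equivariant conditional expectation, so $m_n\leq E(x_n)$. By the mean ergodic theorem, $E(x_n)\to\tau_i(x)$ in $L^1$. The two estimates together prove the lemma.
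\end{proof}

\begin{proof}[Proof of Proposition \ref{PropField}]
Write $R=M_n\otimes D$, so that $\mathrm{C}^*(R,K)=M_n\otimes K$. For a positive $y$ in this algebra, the element $y^\natural=n^{-1}\sum_{i,j}e_{i,j}ye_{j,i}$ belongs to $K$, has the same traces as $y$, and satisfies $y\leq n^2y^\natural$ and $y^\natural\precsim y^{\oplus n^2}$. By (\ref{EqBasic}), it is therefore enough to verify Definition \ref{DefComp} for $c,e\in K$. We may assume $\|c\|\leq1$.

Put $r=4^\ell$, where $\ell$ is the length of the series of $G$, and $\delta=\tmin(c)/2$. Let $\dmax(e)<\delta$ and $\varepsilon>0$. Put $e_0=(e-\varepsilon/2)_+$, and choose a positive contraction $f\in\mathrm{C}^*(e)$ with $fe_0=e_0$. Then $x=c-f$ is a self-adjoint contraction with $\tmin(x)>\delta$. Put $\beta=\delta/8$, and choose $\eta>0$ with $\eta+2\eta/\beta<\varepsilon$.

By Lemma \ref{LemErgodic}, there are a finite set $F\subset G$ and a clopen set $U$ with $\mu(U)>1-\eta$ such that $x_F=|F|^{-1}\sum_{g\in F}g^{-1}(x)$ satisfies $x_F(s)\geq\delta$ for $s\in U$. Take towers for $(G,F,\eta)$ by Lemma \ref{LemTower}, with $|T_j|\geq2/\delta$ if $D$ is diffuse. After subdividing the $z_j$, every level is contained in $U$ or disjoint from $U$. Call a level bad if it is not interior or not contained in $U$. The bad levels have total trace less than $2\eta$. Discard the towers in which the proportion of bad levels exceeds $\beta$. The remaining towers have total trace greater than $1-\varepsilon$.

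Fix a remaining tower, write $T=T_j$, and let $s\in z_j$. Let $H$ be the group of all $g\in G$ which act trivially on a neighborhood of $s$. It acts on $K_s$. For an $H$-invariant state $\nu$ of $K_s$ and $t\in G$, put $\nu_t(y)=\nu(t^{-1}(y)(s))$. If $t(z_j)$ is interior and $g\in F$, then $\nu_{gt}=\nu_{t'}$, and for fixed $g$ the map $t\mapsto t'$ is injective. Hence
\begin{equation}\label{EqTower}
\sum_{t\in T}\nu_t(x)\geq\sum_{t\in T}\nu_t(x_F)-2\beta|T|\geq(\delta-4\beta)|T|=\delta|T|/2.
\end{equation}

We apply Proposition \ref{PropFibre} to the elements $t^{-1}(e_0)(s)$, $t^{-1}(f)(s)$, $t^{-1}(c)(s)$, $t\in T$. Only the additional hypothesis in the commutative case needs comment. If $D$ is diffuse, then $\sum_t\nu_t(c)\geq1$ by (\ref{EqTower}). Otherwise $\cA=A$ and $K\subset B$. A proper invariant ideal $J_0$ of $K$ generates the proper ideal $\spn J_0G$ of $A$, so $G$ acts minimally on the spectrum of $K$. It has finitely many ergodic measures there, since invariant states of $K$ extend to $B$. As $S$ is a finite transitive $G$-set, the action of the stabilizer $H$ on the spectrum of $K_s$ has the same two properties. In all cases we obtain, for almost every $s\in z_j$,
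\[\bigoplus_{t\in T}t^{-1}(e_0)(s)\precsim\Big(\bigoplus_{t\in T}t^{-1}(c)(s)\Big)^{\oplus r}\quad\text{in }K_s\rtimes H.\]

A finite sum $y=\sum_{h\in H}k_hh$ with $k_h\in K$ commutes with all sufficiently small clopen neighborhoods $z'$ of $s$. The formula $\lim_{z'}\|z'y\|$ defines a $\mathrm{C}^*$-seminorm on the algebraic crossed product of $K_s$ by $H$, and so it is dominated by the norm of $K_s\rtimes H$. We approximate a matrix implementing the above subequivalence by such finite sums, and use (\ref{EqBasic}). For all sufficiently small $z'$ this gives
\[\bigoplus_{t\in T}z'\,t^{-1}((e-\varepsilon)_+)\precsim\Big(\bigoplus_{t\in T}z'\,t^{-1}(c)\Big)^{\oplus r}\quad\text{in }\cA,\]
and the same holds for every clopen subset of $z'$. Conjugating the summands by the elements $t$, we get $z''(e-\varepsilon)_+\precsim(z''c)^{\oplus r}$, where $z''=\sum_{t\in T}t(z')$. Finitely many disjoint sets of this kind cover the remaining towers up to arbitrarily small measure. Their sum is the required projection $z$.
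\end{proof}

\begin{proof}[Proof of Proposition \ref{PropOrbit}]
Let $e\in(\spn RL)_+$ and $\varepsilon>0$. Choose a finite set $F\subset L$ and $y\in\operatorname{span}RF$ with $\|e-y^*y\|<\varepsilon/4$. Take towers for $(L,F,\varepsilon/2)$, and let $z$ be the sum of the interior levels. The linear span $E$ of the elements
\[txt'^{-1},\qquad x\in Rz_j,\quad t,t'\in T_j,\]
is a \Cs{} isomorphic to $\bigoplus_jM_{|T_j|}(Rz_j)$. If $t(z_j)$ is interior and $u\in F$, then $u\cdot t(z_j)=t'(hz_j)t^{-1}$, where $h=t'^{-1}ut$. Here $z_j\leq p_h$, so $hz_j\in Rz_j$ by hypothesis. It follows that $yz\in E$.

Let $q$ be the spectral projection of $zy^*yz$ for $(\varepsilon/2,\infty)$ in the von Neumann algebra $E$. Then
\begin{equation}\label{EqOrbit}
zez\leq\|y\|^2q+\varepsilon,\qquad q\precsim(zy^*yz-\varepsilon/4)_+\precsim e.
\end{equation}
Since $R$ is of finite type I, $q$ is equivalent in $E$ to a diagonal projection $q_0$, which belongs to $R$.

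Apply this first to an element $c$ with $\tmin(c)>0$ and a small $\varepsilon$. By (\ref{EqOrbit}) we get a non-zero projection $q_c\in R$ with $q_c\precsim c$. Let $r$ and $\delta$ be given by relative comparison of $R$ for $q_c$. Now let $\dmax(e)<\delta$ and $\varepsilon>0$, and construct $E,z,q,q_0$ for $e$. As $\tau(q_0)<\delta$, there are projections $z'\in D$ of trace arbitrarily close to $1$ with $z'q_0\precsim q_c^{\oplus r}$. Let $z''$ be the largest central projection of $E$ below $z'$. Then $z''\in D$ and
\[\tau(1_E-z'')\leq\max_j|T_j|\cdot\tau(1-z'),\]
so we may assume $\tau(zz'')>1-\varepsilon$. By (\ref{EqOrbit}),
\[(zz''ezz''-\varepsilon)_+\precsim z''q\sim z''q_0\leq z'q_0\precsim c^{\oplus r}.\qedhere\]
\end{proof}

\section{$\Js$-absorption of crossed products}

We now combine the previous sections to pass through one factor of the normal series.

\begin{proposition}\label{PropLayer}
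Let $L_0\subset L\subset N$ be normal subgroups of $G$ such that $L/L_0$ is abelian or locally finite. If every stage with $L\subset R$ is regular, then every stage with $L_0\subset R$ is regular.
\end{proposition}

\begin{proof}
Let $(\cA,R)$ be a stage with $L_0\subset R$. We shall pass to successors at most three times, always along algebras with relative comparison, and arrive at stages whose distinguished subalgebra contains $L$. By Proposition \ref{PropCompletion} (ii), this proves the assertion. We suppress the maps $\theta$ from the notation.

For $u\in L$ put $V_u=Ru\cap R'$. An automorphism of a type I von Neumann algebra which fixes the centre is inner. So there is a unitary $w_u\in Rp_u$ such that $v_u=w_u^*u$ belongs to $V_u$. Note that $v_u^*v_u=v_uv_u^*=p_u$. Moreover $V_u=Dv_u$. Indeed, if $x\in R$ and $xu$ commutes with $D$, then $x(u(d)-d)=0$ for all $d\in D$, whence $x=xp_u$. If in addition $xu=xw_uv_u$ commutes with $R$, then $xw_u\in D$. The space $V_u$ depends only on the coset $uL_0$, and
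\[V_uV_{u'}\subset V_{uu'},\qquad V_u^*=V_{u^{-1}},\qquad g(V_u)=V_{gug^{-1}}\quad(g\in G).\]
Thus $K=\spn\bigcup_{u\in L}V_u$ is a $G$-invariant \Css{} of $R'\cap\spn RN$, generated by $D$ and the $v_u$.

Suppose first that $L/L_0$ is locally finite. Every finite subgroup of $L/L_0$ spans a finite-dimensional subalgebra of each fibre $K_s$, so the fibres are AF-algebras. By Proposition \ref{PropField} (ii), we may pass to the successors along $\mathrm{C}^*(R,K)$.

Suppose next that $L/L_0$ is abelian. Then $V_{uu'}=V_{u'u}$, and hence
\[v_uv_{u'}=\sigma(u,u')v_{u'}v_u\]
for a unitary $\sigma(u,u')\in Dp_up_{u'}$. Let $q_u\in D$ be the difference between $p_u$ and the supremum over $u'\in L$ of the supports of $\sigma(u,u')-p_up_{u'}$. Then $Dq_uv_u$ is the intersection of $V_u$ with the centre of $K$. So $Z=\spn\bigcup_uDq_uv_u$ is a $G$-invariant commutative \Cs{} containing $D$. By Proposition \ref{PropField} (i), we may pass to the successors along $\mathrm{C}^*(R,Z)$.

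Let $(\cA_1,R_1)$ be one of them, and $D_1$ the centre of $R_1$. The image of $Z$ lies in $D_1$, and the image of $K$ commutes with $R_1$. Put $K_1=\mathrm{C}^*(D_1,K)$. Its fibre at a point $s$ of the spectrum of $D_1$ is generated by the unitaries $v_u(s)$ with $p_u(s)=1$. Modulo scalars these form a countable abelian group $\Lambda_s$. If $q_u(s)=1$, then $v_u(s)$ is a scalar. Since $L$ is countable and $D\to D_1$ preserves the trace, the following holds for almost every $s$: whenever $p_u(s)=1$ and $q_u(s)=0$, there is $u'$ such that $v_u(s)$ and $v_{u'}(s)$ do not commute. For these $s$, the fibre is a quotient of a twisted group \Cs{} of $\Lambda_s$ with non-degenerate commutator form. Such an algebra is simple with a unique tracial state \cite{Sla}. It is a matrix algebra if $\Lambda_s$ is finite, and is $\Js$-absorbing otherwise \cite[Proposition 3.1]{Oml}. In both cases it has strict comparison \cite{Ror}. By Proposition \ref{PropField} (iii), we may pass to the successors along $\mathrm{C}^*(R_1,K_1)$.

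In either case we have reached stages $(\cA_2,R_2)$ such that $R_2$ contains the images of $R$ and $K$, and its centre $D_2$ contains $D$. Let $u\in L$, and let $p\in D_2$ be a projection such that $u$ acts trivially on $D_2p$. If $q\in D$ is a projection with $q\,u(q)=0$, then $pq=u(pq)\leq u(q)$, so $pq=0$. The supremum of these $q$ is $1-p_u$. Therefore $p\leq p_u$, and $up=w_uv_up\in R_2$. By Proposition \ref{PropOrbit}, we may pass to the successors along $\spn R_2L$, and their distinguished subalgebras contain $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
There is no stage with $N\subset R$, because a unital embedding of $B$ into $M_n\otimes D$ would give an $n$-dimensional representation of $B$. So it is vacuously true that all stages with $N\subset R$ are regular. Apply Proposition \ref{PropLayer} successively to the pairs $N\cap G_{i+1}\subset N\cap G_i$ for $i=0,\dots,\ell-1$. It follows that every stage is regular. For the stage $(A,\C)$ this says that $A\otimes\Js\cong A$.
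\end{proof}

We end with two applications to crossed products. The first is a counterpart of the theorem of \cite{Sat} in which the coefficient algebra is not assumed to be simple or $\Js$-absorbing. The crossed product itself may have infinitely many extremal traces.

\begin{corollary}
Let $B$ be a \Cs{} generated by a countable solvable group $N$ of unitaries, and suppose that $B$ has no non-zero finite-dimensional representation. Let $\Gamma\in\cS$ act on $B$, leaving $N$ globally invariant, with only finitely many extremal invariant tracial states. Then every simple quotient of $B\rtimes\Gamma$ absorbs $\Js$.
\end{corollary}

\begin{proof}
The derived series of $N$ shows that $N\rtimes\Gamma\in\cS$. The invariant tracial states of the image of $B$ form a face of the simplex of invariant tracial states of $B$. So Theorem \ref{ThmMain} applies to the images of $N\rtimes\Gamma$ and $N$.
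\end{proof}

In the second, no assumption is made on the dimension of the space or on the measure of the fixed point sets.

\begin{corollary}
Let $\Gamma\in\cS$ be an infinite group acting on a compact metrizable space $X$, and let $\sigma$ be a $2$-cocycle with values in $C(X,\T)$. If $C(X)\rtimes_\sigma\Gamma$ is simple and has finitely many extremal tracial states, then it is $\Js$-absorbing and satisfies the UCT. Hence it is classified by its Elliott invariant.
\end{corollary}

\begin{proof}
Choose a countable $\Gamma$-invariant subgroup of $C(X,\T)$ which generates $C(X)$ and contains the values of $\sigma$. Together with the canonical unitaries it generates a group in $\cS$, so Corollary \ref{CorMain} gives $\Js$-absorption. Nuclear \Cs s of twisted second countable Hausdorff \'etale groupoids satisfy the UCT \cite{BL}. For the classification theorem in this form, see \cite{CETWW}.
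\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BL} S. Barlak and X. Li, \emph{Cartan subalgebras and the UCT problem}, Adv. Math. 316 (2017).
\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple \Cs s}, Invent. Math. 224 (2021).
\bibitem{Con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).
\bibitem{CFW} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems 1 (1981).
\bibitem{EM} C. Eckhardt and P. McKenney, \emph{Finitely generated nilpotent group \Cs s have finite nuclear dimension}, J. Reine Angew. Math. 738 (2018).
\bibitem{EW} C. Eckhardt and J. Wu, \emph{Nuclear dimension and virtually polycyclic groups}, arXiv:2408.07223.
\bibitem{EN} G. A. Elliott and Z. Niu, \emph{The \Cs{} of a minimal homeomorphism of zero mean dimension}, Duke Math. J. 166 (2017).
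\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. 639 (2010).
\bibitem{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.
\bibitem{HO} I. Hirshberg and J. Orovitz, \emph{Tracially $\Js$-absorbing \Cs s}, J. Funct. Anal. 265 (2013).
\bibitem{KM} A. S. Kechris and B. D. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math. 1852, Springer, 2004.
\bibitem{KN} D. Kerr and P. Naryshkin, \emph{Elementary amenability and almost finiteness}, arXiv:2107.05273.
\bibitem{KS} D. Kerr and G. Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. 374 (2020).
\bibitem{Lor} T. A. Loring, \emph{Lifting solutions to perturbing problems in \Cs s}, Fields Institute Monographs 8, Amer. Math. Soc., 1997.
\bibitem{Mac} G. W. Mackey, \emph{Unitary representations of group extensions. I}, Acta Math. 99 (1958).
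\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\Js$-absorption of nuclear \Cs s}, Acta Math. 209 (2012).
\bibitem{Nar} P. Naryshkin, \emph{Polynomial growth, comparison, and the small boundary property}, Adv. Math. 406 (2022).
\bibitem{Oml} T. Omland, \emph{Selflessness for twisted group \Cs s of amenable groups and their inclusions}, arXiv:2606.27198.
\bibitem{OAI} OpenAI, \emph{Equivariant Jiang--Su stability for amenable actions in the unital stably finite case}, preprint, 2026, github.com/openai/math.
\bibitem{Ror} M. R\o rdam, \emph{The stable and the real rank of $\Js$-absorbing \Cs s}, Internat. J. Math. 15 (2004).
\bibitem{Sat} Y. Sato, \emph{Actions of amenable groups and crossed products of $\Js$-absorbing \Cs s}, Adv. Stud. Pure Math. 80 (2019).
\bibitem{Sla} J. Slawny, \emph{On factor representations and the \Cs{} of canonical commutation relations}, Comm. Math. Phys. 24 (1972).
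\bibitem{SW} G. Szab\'o and L. Wouters, \emph{Dynamical McDuff-type properties for group actions on von Neumann algebras}, arXiv:2301.11748.
\bibitem{Vil} J. Villadsen, \emph{On the stable rank of simple \Cs s}, J. Amer. Math. Soc. 12 (1999).
\end{thebibliography}

\end{document}
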